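\documentclass{article}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{const}[thm]{Construction}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Perf}{\operatorname{Perf}}
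\newcommand{\cone}{\operatorname{cone}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\uS}{\overline{\operatorname{Sdim}}}
\newcommand{\lS}{\underline{\operatorname{Sdim}}}

\title{Transcendental entropy and dimension of Serre functors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the powers of the Serre functor of a category glued along a graph from a \textsl{marking} of that graph. These markings resemble the ones by which Stern and Szegedy encode $r$-spin surfaces, with functors in place of $\Zb/r$-valued edge labels. We use them to construct finite-dimensional algebras of finite global dimension whose Serre dimensions are transcendental, and one whose Serre functor has transcendental exponential growth rate. This gives negative answers to the question of Dimitrov, Haiden, Katzarkov and Kontsevich on the algebraicity of categorical entropy, and to the question of Elagin and Lunts on the rationality of Serre dimension. We also obtain a derived autoequivalence of a smooth projective variety with transcendental growth rate, and we show that equality of entropies of Serre functors is undecidable.
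\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Iterating the Serre functor of a smooth projective variety holds no surprises: complexes move at a speed equal to the dimension, and their cohomology grows polynomially. For the path algebra of a quiver the growth can be exponential, but it is read off from the Coxeter matrix. Two invariants record such behaviour in an arbitrary smooth and proper dg category. The \textsl{entropy} $h_t(F)$ of an endofunctor $F$, introduced by Dimitrov, Haiden, Katzarkov and Kontsevich \cite{DHKK}, is a function of a real parameter $t$, and $e^{h_0(F)}$ is the exponential growth rate of the powers of $F$. The upper and lower \textsl{Serre dimensions} of Elagin and Lunts \cite{EL} are the slopes of this function at $t=\pm\infty$ when $F$ is the Serre functor.

These invariants have since been computed in many cases, among them spherical twists composed with line bundles \cite{Fan,Ouchi}, residual categories of Fano complete intersections \cite{KP}, and Fukaya categories of graded surfaces \cite{CES}. The growth rates found there are algebraic, and the Serre dimensions are rational. Two questions ask whether this is always so.
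\begin{enumerate}
\item Is entropy algebraic \cite[Sec.\,4]{DHKK}? That is, is $e^{h_0(F)}$ an algebraic number, and do the points $(e^t,e^{h_t(F)})$ lie on an algebraic curve?
\item Are Serre dimensions rational \cite{EL}?
\end{enumerate}
To our knowledge both have remained open. The closest earlier results concern neighbouring invariants. Bell, Diller and Jonsson \cite{BDJ} found a rational self-map of the plane with transcendental dynamical degree, but such a map does not give a functor compatible with iteration. Fan and Filip \cite{FF} related the slopes of $h_t(F)$ to rotation numbers, for autoequivalences of elliptic curves among others.

This paper has two aims. The first is a combinatorial description of the powers of the Serre functor for a large class of glued categories. The second is to use that description to answer both questions in the negative, already for Serre functors of finite-dimensional algebras.

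\subsection*{Marked graphs}

Stern and Szegedy \cite{SS}, building on \cite{RS,DK}, record an $r$-spin structure on a surface by three pieces of data on a cell decomposition, or equivalently on its dual graph. These are an orientation of every edge, a marked edge for every vertex of the dual graph, and a label in $\Zb/r$ for every edge. A Dehn twist acts by the deck transformation given by the holonomy of its circle. In the associated field theory, the generating deck transformation becomes the Nakayama automorphism.

The Serre functor is the derived Nakayama functor, and we describe it by the same three pieces of data:
\begin{center}
\begin{tabular}{rcl}
\textsl{$r$-spin surfaces} && \textsl{glued categories}\\[2pt]
edge orientation &$\longleftrightarrow$& direction of gluing\\
edge label in $\Zb/r$ &$\longleftrightarrow$& gluing functor\\
marked edge at a vertex &$\longleftrightarrow$& edge along which a cone splits\\
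Nakayama automorphism &$\longleftrightarrow$& Serre functor.
\end{tabular}
\end{center}
On an annulus, the powers of the Serre functor wind around the core and collect powers of the holonomy. Our model resembles that of \cite{SS}, but our proofs do not depend on the theorems there.

The important freedom is that our labels need not be invertible. The powers of the Serre functor are then iterated cones, the categorical continuants of \cite{DKS}, and their size usually depends on unknown cancellations. The marked edges remove this difficulty. They force every long exact sequence to break into short ones, whatever functors sit on the unmarked edges (Theorem~\ref{thm:rec}). The argument is a categorical form of the leading-term method for preprojective algebras, compare \cite{EE}.

\subsection*{Transcendence}

We work over $\Cb$, and all algebras below are finite-dimensional and of finite global dimension. We prove the following.
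\begin{itemize}
\item For every rational $c\in(-1,1)$ there is an algebra with $12$ simple modules whose upper and lower Serre dimensions are $2\pm\frac1\pi\arccos c$. These numbers are transcendental unless $c\in\{0,\pm\frac12\}$ (Theorem~\ref{thm:dim} and Corollary~\ref{cor:dim}).
\item There is an algebra with $17$ simple modules whose Serre functor $S$ has transcendental growth rate $e^{h_0(S)}\approx 11.036$ (Theorem~\ref{thm:ent}).
\item The same number is the growth rate of a derived autoequivalence of a smooth projective variety (Theorem~\ref{thm:var}).
\item No algorithm decides whether the Serre functors of two algebras defined over $\Qb$ have the same entropy at $t=0$ (Theorem~\ref{thm:undec}).
\end{itemize}
Two further ideas come from earlier work. Growth rates appear as roots of renewal equations in \cite{Fan,Ouchi}, and \cite{BDJ} obtains transcendence from such an equation. Encoding Diophantine equations in dimensions of graded vector spaces goes back to Anick \cite{Anick}.

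\subsection*{Structure of the paper}

Section~\ref{sec:pre} fixes conventions on entropy and gluing. Section~\ref{sec:model} introduces marked graphs, proves the recursion they satisfy, and solves it for two graphs. In Section~\ref{sec:labels} we construct the functors which serve as labels. The main theorems are proved in Section~\ref{sec:main}. Two computations are deferred to an appendix.

\section{Serre functors and gluing}\label{sec:pre}

\subsection{Entropy and Serre dimension}

By a \textsl{category} we mean a smooth, proper, pretriangulated and idempotent complete dg category over $\Cb$. \textsl{Functors} are given by bimodules. They have left and right adjoints of the same kind, and natural transformations have cones. We write $M^L$ for the left adjoint of $M$. See \cite{AL,KL,Orl16} for this framework.

We write $\Hom^*(X,Y)=\bigoplus_i\Hom(X,Y[i])$, and $\hom(X,Y)$ for its total dimension. Every category has a Serre functor $S$, characterized by $\Hom^*(X,Y)^\vee\cong\Hom^*(Y,SX)$. It commutes with all equivalences, and $M^{LL}\cong S^{-1}MS$ for every functor $M$.

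A \textsl{generator} is an object $G$ from which all objects are obtained by shifts, cones and direct summands. Since $\hom$ is subadditive in exact triangles, for any $X,Y$ there is a constant $\kappa$ such that
\begin{equation}\label{eq:compare}
\hom(X,FY)\le\kappa\cdot\hom(G,FG)\qquad\text{for all endofunctors }F.
\end{equation}

\begin{defn}[\cite{DHKK,EL}]
Let $G$ be a generator. The \textsl{entropy} of an endofunctor $F$ is
\[
h_t(F)=\lim_{k\to\infty}\frac1k\log\sum_i\dim\Hom^i(G,F^kG)\,e^{-it}.
\]
Let $e_-(k)$ and $e_+(k)$ be the smallest and the largest degree of $\Hom^*(G,S^kG)$. The \textsl{upper} and \textsl{lower Serre dimensions} are
\[
\uS=\lim_{k\to\infty}\frac{-e_-(k)}{k},\qquad \lS=\lim_{k\to\infty}\frac{-e_+(k)}{k}.
\]
\end{defn}

These limits exist and do not depend on $G$. The formula for $h_t$ agrees with the original definition by \cite[Sec.\,2]{DHKK}. By \cite{EL} we have $\uS=\lim_{t\to+\infty}h_t(S)/t$ and $\lS=\lim_{t\to-\infty}h_t(S)/t$. For an algebra $A$, these invariants refer to $\Perf(A)$.

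\begin{lem}\label{lem:V}
Suppose that $G_0\oplus S^{-1}G_0$ is a generator, and put $V_k=\Hom^*(G_0,S^{-k}G_0)$.
\begin{enumerate}
\item We have $h_0(S)=\limsup_k\frac1k\log\dim V_k$.
\item If the largest and smallest degrees of $V_k$ are $\alpha k+O(1)$ and $\beta k+O(1)$, then $\uS=\alpha$ and $\lS=\beta$.
\end{enumerate}
\end{lem}

\begin{proof}
For $G=G_0\oplus S^{-1}G_0$, Serre duality gives
\[
\Hom^*(G,S^{k+1}G)^\vee\cong\Hom^*(G,S^{-k}G)\cong V_{k-1}\oplus V_k^{\oplus2}\oplus V_{k+1}.\qedhere
\]
\end{proof}

\subsection{Gluing and mutation}

\begin{defn}\label{def:glue}
Let $M:\Bc\to\Ac$ be a functor. A \textsl{gluing along $M$} is a category $\Dc$ together with fully faithful functors $i:\Ac\to\Dc$ and $i':\Bc\to\Dc$ and a transformation $\varepsilon:iM\to i'$, such that
\begin{enumerate}
\item $\Hom^*(i'Y,iX)=0$ for all $X,Y$, and the images of $i$ and $i'$ generate $\Dc$;
\item $\varepsilon$ induces isomorphisms $\Hom^*(X,MY)\cong\Hom^*(iX,i'Y)$.
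\end{enumerate}
\end{defn}

A gluing exists for every $M$, see \cite[Sec.\,4]{KL} and \cite[Sec.\,3]{Orl16}. Recall that a generator $T$ is \textsl{tilting} if $\Hom^*(T,T)$ lies in degree $0$. The category is then $\Perf(\End T)$.

\begin{rmk}\label{rmk:tilt}
Let $T_0\in\Ac$ and $T_1\in\Bc$ be tilting, and suppose that $\Hom^*(T_0,MT_1)$ lies in degree $0$. Then $iT_0\oplus i'T_1$ is tilting. Its endomorphism algebra is the triangular matrix algebra with diagonal entries $\End T_0$ and $\End T_1$ and corner $\Hom(T_0,MT_1)$. It has finite global dimension because the diagonal entries do, and its simple modules are those of the diagonal entries.
\end{rmk}

The next lemma is the usual mutation \cite{BK}. We include the proof because we will need the explicit form of the maps. Let $\eta:\id\to MM^L$ be the unit, and define $i'':\Ac\to\Dc$ by the exact triangle
\begin{equation}\label{eq:mut}
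i\xrightarrow{\ \alpha\ }i'M^L\xrightarrow{\ \varepsilon'\ }i'',\qquad \alpha=(\varepsilon M^L)\circ(i\eta).
\end{equation}

\begin{lem}\label{lem:mut}
The data $(i',i'',\varepsilon')$ exhibit $\Dc$ as a gluing along $M^L$. Moreover $S\,i''X\cong i\,SX[1]$ for all $X\in\Ac$.
\end{lem}

\begin{proof}
Precomposition with $\alpha$ is a map $\Hom^*(i'M^LX,i'Y)\to\Hom^*(iX,i'Y)$. Under Definition~\ref{def:glue} it is the adjunction isomorphism $\Hom^*(M^LX,Y)\cong\Hom^*(X,MY)$. Hence $\Hom^*(i''X,i'Y)=0$.

Since $\Hom^*(i'-,i-)=0$, the triangle shows that $\varepsilon'$ induces $\Hom^*(Y,M^LX)\cong\Hom^*(i'Y,i''X)$, and that
\[
\Hom^*(i''X,i''X')\cong\Hom^*(i''X,iX'[1])\cong\Hom^*(X,X').
\]
So $i''$ is fully faithful. The images of $i'$ and $i''$ generate $\Dc$ by \eqref{eq:mut}.

Finally $\Hom^*(i'Y,Si''X)\cong\Hom^*(i''X,i'Y)^\vee=0$, so $Si''X$ lies in the image of $i$. It is identified by
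\[
\Hom^*(iX',Si''X)\cong\Hom^*(i''X,iX')^\vee\cong\Hom^*(X[1],X')^\vee\cong\Hom^*(X',SX[1]).\qedhere
\]
\end{proof}

\section{A combinatorial model for powers of the Serre functor}\label{sec:model}

\subsection{Marked graphs}

\begin{defn}
A \textsl{labelled graph} $\Gamma$ is a finite graph whose vertices are divided into \textsl{even} and \textsl{odd} ones, with every edge oriented from an odd vertex to an even one, together with
\begin{itemize}
\item a category $\Cc_v$ for every vertex $v$;
\item a functor $M^e:\Cc_w\to\Cc_v$, the \textsl{label}, for every edge $e:w\to v$.
\end{itemize}
Multiple edges are allowed. We put $M^e_1=M^e$ and $M^e_{n+1}=(M^e_n)^L$. Thus $M^e_n$ starts at the endpoint of $e$ which has the parity of $n$.
\end{defn}

\begin{const}\label{con:D}
Let $\Ac$ and $\Bc$ be the products of the $\Cc_v$ over the even and the odd vertices, and let $M_n=\bigoplus_eM^e_n$. Define $\Dc(\Gamma)$ to be the gluing along $M_1:\Bc\to\Ac$, with structure maps $(i_0,i_1,\varepsilon_1)$. Applying Lemma~\ref{lem:mut} repeatedly gives functors $i_n$, defined on $\Ac$ for $n$ even and on $\Bc$ for $n$ odd, and exact triangles
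\begin{equation}\label{eq:tri}
i_{n-2}\xrightarrow{\ \alpha_n\ }i_{n-1}M_n\xrightarrow{\ \varepsilon_n\ }i_n,\qquad
\alpha_n=(\varepsilon_{n-1}M_n)\circ(i_{n-2}\eta),\qquad n\ge2.
\end{equation}
Here $\eta:\id\to M_{n-1}M_n$ is the unit, which is the sum of the units $\eta^e:\id\to M^e_{n-1}M^e_n$. The same lemma gives
\begin{equation}\label{eq:serre}
S^{-k}i_0X\cong i_{2k}(S^{-k}X)[-k]\qquad(X\in\Ac,\ k\ge0).
\end{equation}
\end{const}

\begin{defn}
A \textsl{marking} of $\Gamma$ assigns to each vertex $v$ an incident edge $e(v)$, with different edges for different vertices. It is \textsl{admissible} if the unit
\[
\eta^{e(v)}:Y\to M^{e(v)}_{n-1}M^{e(v)}_nY
\]
is a split monomorphism for all $v$, all $Y\in\Cc_v$, and all $n\ge2$ of the parity of $v$.
\end{defn}

\begin{rmk}\label{rmk:adm}
The condition at $v$ holds if the label of $e(v)$ is an equivalence. It also holds if $\Cc_v=\Perf(\Cb)$ and the label is non-zero. In that case the unit at $Y=\Cb$ is a non-zero map in $\Perf(\Cb)$, so it splits, and every object is a sum of shifts of $\Cb$. No condition is placed on unmarked edges.
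\end{rmk}

\subsection{The recursion}

Fix an object $Z\in\Ac$. For a vertex $v$ of the parity of $n$ and for $Y\in\Cc_v$, put
\[
H_n(Y)=\Hom^*(i_0Z,i_nY),\qquad H_{-1}=0.
\]
In particular $H_0(Y)=\Hom^*(Z,Y)$.

\begin{thm}\label{thm:rec}
Let $\Gamma$ carry an admissible marking. For $n\ge1$, $v$ of the parity of $n$, and $Y\in\Cc_v$, there is a short exact sequence of graded vector spaces
\[
0\longrightarrow H_{n-2}(Y)\xrightarrow{\ \alpha_n\ }\bigoplus_{e\ni v}H_{n-1}(M^e_nY)\xrightarrow{\ \varepsilon_n\ }H_n(Y)\longrightarrow0.
\]
The map $\varepsilon_n$ is injective on each summand with $e\ne e(v)$.
\end{thm}

\begin{proof}
We use induction on $n$. For $n=1$, the map $\varepsilon_1$ is an isomorphism by Definition~\ref{def:glue}.

Let $n\ge2$, let $e=e(v)$, and let $w$ be the other endpoint of $e$. By \eqref{eq:tri} and the naturality of $\varepsilon_{n-1}$, the $e$-component of $\alpha_n$ is the composite
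\[
H_{n-2}(Y)\xrightarrow{\ \eta^e\ }H_{n-2}(M^e_{n-1}M^e_nY)\xrightarrow{\ \varepsilon_{n-1}\ }H_{n-1}(M^e_nY).
\]
The first map is injective by admissibility. The second is the restriction of $\varepsilon_{n-1}$ to the summand $e$, for the object $M^e_nY\in\Cc_w$. Since $e\ne e(w)$, it is injective by induction.

Thus $\alpha_n$ is injective in every degree, and the long exact sequence of \eqref{eq:tri} breaks into short exact sequences. An element in the image of $\alpha_n$ whose $e(v)$-component vanishes is zero. This gives the last assertion.
\end{proof}

\begin{lem}\label{lem:gen}
Suppose that every odd vertex lies on an edge whose label is an equivalence. If $Z$ generates $\Ac$, then $i_0Z\oplus S^{-1}i_0Z$ generates $\Dc(\Gamma)$.
\end{lem}

\begin{proof}
The thick subcategory generated by this object contains $i_0\Ac$, and it contains $i_2\Ac$ by \eqref{eq:serre}. By \eqref{eq:tri} it contains $i_1M_2X$ for all $X\in\Ac$. By assumption every object of $\Bc$ is a summand of some $M_2X$.
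\end{proof}

\subsection{Annuli}

Let $\Phi$ be an autoequivalence of a category $\Cc$. The \textsl{annulus with holonomy $\Phi$} is the graph with an even vertex $0$ and an odd vertex $1$, both carrying $\Cc$, and two edges labelled $\id$ and $\Phi$. Marking one edge at each vertex is admissible. We denote the resulting category by $\Dc(\Cc,\Phi)$.

\begin{prop}\label{prop:ann}
For $X,Y\in\Cc$ and $k\ge0$ we have, in $\Dc(\Cc,\Phi)$,
\[
\hom(i_0X,S^{-k}i_0Y)=\sum_{|j|\le k}\hom(X,\Phi^jS^{-k}Y).
\]
\end{prop}

\begin{proof}
This follows by solving the recursion of Theorem~\ref{thm:rec}, see Appendix~\ref{app:rec}.
\end{proof}

We call the pair $(\Cc,\Phi)$ \textsl{slow} if $\Cc$ has a generator $T$ such that $\Phi T\cong T$ and $\hom(T,S^{-k}T)$ is bounded by a polynomial in $k\ge0$. By \eqref{eq:compare}, for any $X,Y$ the number $\hom(X,\Phi^jS^{-k}Y)$ is then bounded by a polynomial in $k$, uniformly in $j$.

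Given a non-zero object $G\in\Cc$, we attach a \textsl{leaf} to the annulus. This is a new even vertex carrying $\Perf(\Cb)$, joined to the vertex $1$ by an edge with label $\Hom^*(G,-)$. Marking this edge at the new vertex extends the marking admissibly, by Remark~\ref{rmk:adm}. We denote the resulting category by $\Dc(\Cc,\Phi,G)$.

\begin{prop}\label{prop:leaf}
Let $(\Cc,\Phi)$ be slow and let $\hom(G,G)\ge3$. Put
\[
C(z)=\sum_{k\ge0}c_kz^k,\qquad c_k=\sum_{|j|\le k}\hom(G,\Phi^jS^{-k}G).
\]
Then the equation $z\,(C(z)-1)=1$ has a unique solution $z_0\in(0,1)$, and the Serre functor of $\Dc(\Cc,\Phi,G)$ has $h_0(S)=-\log z_0$.
\end{prop}

\begin{proof}
The series $z(C(z)-1)$ has non-negative coefficients, converges on $[0,1)$, and is at least $2z$. So $z_0$ exists and is unique.

Take $Z=(T,\Cb)\in\Ac=\Cc\times\Perf(\Cb)$, and let $u_m=\dim H_{2m}(\Cb)$, evaluated at the leaf. In Appendix~\ref{app:rec} we deduce from Theorem~\ref{thm:rec} that
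\begin{align}
u_{m+1}+u_m&=b_m+\sum_{l\le m}u_l\,c_{m-l},\qquad u_0=1,\label{eq:renew}\\
u_m\le\hom(i_0Z,S^{-m}i_0Z)&\le P(m)\sum_{l\le m}u_l,\label{eq:bound}
\end{align}
where $P$ is a polynomial and the $b_m$ are non-negative and polynomially bounded. Equation \eqref{eq:renew} says that
\[
\sum_mu_mz^m=\frac{1+z\sum_mb_mz^m}{1-z(C(z)-1)}.
\]
This series converges for $0\le z<z_0$ and is unbounded as $z\to z_0$, so its radius of convergence is $z_0<1$. By \eqref{eq:bound} the same holds for $\sum_m\hom(i_0Z,S^{-m}i_0Z)z^m$. Lemmas~\ref{lem:gen} and~\ref{lem:V} complete the proof.
\end{proof}

\section{Two families of labels}\label{sec:labels}

\subsection{Rotations of an elliptic curve}\label{sec:ell}

Let $E$ be an elliptic curve with origin $o$ and involution $\iota=-1$, and let $\Cc=D^b([E/\iota])$. The stack $[E/\iota]$ is a weighted projective line of type $(2,2,2,2)$. Hence $\Cc$ has a tilting object $T$ which is a sum of six line bundles \cite{GL}. Let $U:\Cc\to D^b(E)$ forget the equivariant structure. Then $\Hom^*(X,Y)=\Hom^*(UX,UY)^\iota$ and $US\cong U[1]$.

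A semistable sheaf on $E$ has a \textsl{phase} $\phi\in(0,1]$, defined by $-\deg+\sqrt{-1}\,\rk\in\Rb_{>0}\,e^{\sqrt{-1}\pi\phi}$. Its shift by $m$ has phase $\phi+m$. We say that $Y\in\Cc$ has phase $\phi$ if $UY$ is a shift of a non-zero semistable sheaf and has phase $\phi$. Semistability and Serre duality on $E$ give, for objects which have phases,
\begin{equation}\label{eq:phase}
\Hom^i(X,Y)\ne0\quad\Longrightarrow\quad0\le\phi(Y)+i-\phi(X)\le1.
\end{equation}

\begin{const}\label{con:F}
Fix integers $a$ and $d\ge1$ with $|a|<2d$, and put $\theta=\frac1\pi\arccos\frac{a}{2d}\in(0,1)$. Consider three endofunctors of $D^b(E)$: pullback along multiplication $[d]:E\to E$, tensor product with $\Oc(a\cdot o)$, and the Fourier--Mukai transform $\mathcal F$ given by the normalized Poincar\'e bundle.

The map $[d]$ commutes with $\iota$, the divisor $a\cdot o$ is invariant, and the Poincar\'e bundle is linearized for $\iota\times\iota$. So all three lift to functors on $\Cc$ commuting with $U$, and the last two lifts are equivalences \cite{Ploog}. We define
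\[
F=\mathcal F\circ\bigl(-\otimes\Oc(a\cdot o)\bigr)\circ[d]^*:\Cc\to\Cc,\qquad F_1=F,\qquad F_{n+1}=F_n^L.
\]
\end{const}

\begin{prop}\label{prop:rot}
There is a homeomorphism $f$ of $\Rb$ with $f(1)=\frac12$ and
\[
|f^m(x)-x+m\theta|\le1\qquad(x\in\Rb,\ m\in\Zb),
\]
such that $F_n$ sends objects of phase $x$ to objects of phase $f(x)$ for $n$ odd, and of phase $f^{-1}(x)$ for $n$ even.
\end{prop}

\begin{proof}
The three functors send $(\rk,\deg)$ to $(\rk,d^2\deg)$, to $(\rk,\deg+a\rk)$, and to $(\deg,-\rk)$, respectively. The first two preserve semistable sheaves. The third preserves shifts of semistable sheaves and lowers phases by $\frac12$ \cite[Ch.\,14]{Pol}. So each acts on phases by an increasing homeomorphism of $\Rb$ which commutes with integer translations and lifts the action of its matrix on rays. Let $f$ be the composite. Torsion sheaves have phase $1$, and they show that $f(1)=\frac12$.

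Since $[d]$ is finite \'etale, the left adjoint of $[d]^*$ is $[d]_*$. It preserves semistable sheaves, because $[d]^*[d]_*Y$ is a sum of translates of $Y$. It sends $(\rk,\deg)$ to $(d^2\rk,\deg)$, so it acts on phases inversely to $[d]^*$. Hence $F_2$ acts by $f^{-1}$. The claim for all $n$ follows from $F_{n+2}\cong S^{-1}F_nS$.

The matrix of $F$ is $\left(\begin{smallmatrix}a&d^2\\-1&0\end{smallmatrix}\right)$, with eigenvalues $d\,e^{\pm\sqrt{-1}\pi\theta}$. Therefore $f$ is conjugate to the translation by some $\tau\equiv\pm\theta\pmod2$, through an increasing homeomorphism commuting with integer translations. This gives $|f^m(x)-x-m\tau|\le1$. The matrix has no real eigenvector, so $f(x)-x$ is never an integer. As $f(1)-1=-\frac12$, we get $-1<f(x)-x<0$ for all $x$. Thus $\tau\in[-1,0]$, which forces $\tau=-\theta$.
\end{proof}

\subsection{Automorphisms of products of projective lines}

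Let $N\ge2$ and $X=(\Pb^1)^N$, with canonical bundle $K$. Fix a non-zero effective divisor $H\subset X$, a point $x\in X$, and automorphisms $g_1,\dots,g_N$, where $g_s$ acts only on the $s$-th factor. For $j\in\Zb^N$ write $g^j=g_1^{j_1}\cdots g_N^{j_N}$. Put
\[
\Gc=\Oc_H[-1]\oplus\Oc_x[-N].
\]

\begin{const}\label{con:tower}
The bundle $T_0=(\Oc\oplus\Oc(1))^{\boxtimes N}$ is tilting in $\Cc_0=D^b(X)$. Lifts of the $g_s$ to $GL_2$ act on $B_0=\End T_0$ by commuting automorphisms $\varphi_s$, and these induce the functors $\Phi_s=g_{s*}$.

For $1\le s\le N-1$ we define inductively
\[
\Cc_s=\Dc(\Cc_{s-1},\Phi_s),\qquad T_s=i_0T_{s-1}\oplus i_1T_{s-1}.
\]
By Remark~\ref{rmk:tilt}, $T_s$ is tilting. The algebra $B_s=\End T_s$ is triangular, with two diagonal entries $B_{s-1}$. Its corner is the sum of the bimodule $B_{s-1}$ and its twist by $\varphi_s$.

For $t>s$ the automorphism $\varphi_t$ commutes with $\varphi_s$, so it acts entrywise on $B_s$. We again write $\Phi_t$ for the induced autoequivalence of $\Cc_s$. It fixes $T_s$ and commutes with $i_0$.

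Let $G\in\Cc_{N-1}$ be the image of $\Gc$ under the successive embeddings $i_0$, and put
\[
\Dc(g,H,x)=\Dc(\Cc_{N-1},\Phi_N,G).
\]
\end{const}

\begin{prop}\label{prop:tower}
The category $\Dc(g,H,x)$ has a full exceptional collection. It is $\Perf(A)$ for a finite-dimensional algebra $A$ of finite global dimension with $4^N+1$ simple modules. Its Serre functor has $h_0(S)=-\log z_0$, where $z_0\in(0,1)$ is determined by
\begin{equation}\label{eq:ck}
z_0\Bigl(\sum_{k\ge0}c_kz_0^k-1\Bigr)=1,\qquad
c_k=\sum_{j\in[-k,k]^N\cap\Zb^N}\hom\bigl(\Gc,\;g^j_*\Gc\otimes K^{-k}\bigr).
\end{equation}
\end{prop}

\begin{proof}
The category $D^b(X)$ has a full exceptional collection of length $2^N$, and such collections concatenate under gluing. The final length is $2\cdot2^{N-1}\cdot2^N+1=4^N+1$.

Let $L$ be a line bundle summand of $T_0$. Then $\Hom^*(\Oc_x,L)$ lies in degree $N$. Neither $L$ nor $L(H)$ has higher cohomology, so $\Hom^*(\Oc_H,L)$ is the cokernel of the injection $H^0(L)\to H^0(L(H))$, placed in degree $1$. Thus $\Hom^*(\Gc,T_0)$ lies in degree $0$. Since $\Hom^*(i_0Y,T_s)\cong\Hom^*(Y,T_{s-1})^{\oplus3}$, so does $\Hom^*(G,T_{N-1})$. Remark~\ref{rmk:tilt}, applied to $(T_{N-1},\Cb)$ and $T_{N-1}$, now gives the algebra $A$.

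The pair $(\Cc_0,\Phi_1)$ is slow. If $(\Cc_{s-1},\Phi_s)$ is slow, then Proposition~\ref{prop:ann} gives
\[
\hom(i_0T_{s-1},S^{-k}i_0T_{s-1})=(2k+1)\hom(T_{s-1},S^{-k}T_{s-1}),
\]
which is polynomially bounded. By Lemma~\ref{lem:gen} and \eqref{eq:compare}, the pair $(\Cc_s,\Phi_{s+1})$ is slow as well. Also $\hom(G,G)\ge\hom(\Oc_x,\Oc_x)=2^N\ge3$.

So Proposition~\ref{prop:leaf} applies. Using Proposition~\ref{prop:ann} a further $N-1$ times turns its coefficients $c_k$ into those of \eqref{eq:ck}.
\end{proof}

\section{Transcendental invariants of Serre functors}\label{sec:main}

\subsection{Serre dimension}

\begin{thm}\label{thm:dim}
For every rational number $c\in(-1,1)$ there is a finite-dimensional algebra of finite global dimension, with $12$ simple modules, for which
\[
\uS=2+\frac{\arccos c}{\pi},\qquad\lS=2-\frac{\arccos c}{\pi}.
\]
\end{thm}

\begin{proof}
Write $c=a/2d$, and let $\Cc$, $T$, $F$, $\theta$ and $f$ be as in Section~\ref{sec:ell}. Let $\Gamma$ have an even vertex $0$ and an odd vertex $1$, both carrying $\Cc$, and three edges $e_0,e_1,e_2$ with labels $\id,\id,F$. The marking $e(0)=e_0$, $e(1)=e_1$ is admissible.

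We first show that $\Dc(\Gamma)$ comes from an algebra. The objects $T^\pm=T\otimes\Oc(\pm q\cdot o)$ are tilting, and their summands have phases in $(0,1)$. As $q\to\infty$, the phases of the summands of $T^-$, $T^+$ and $FT^+$ tend to $0$, $1$ and $\frac12$, respectively. For large $q$, each summand of $T^+$ or $FT^+$ therefore exceeds each summand of $T^-$ in phase by a number strictly between $0$ and $1$. By \eqref{eq:phase},
\[
\Hom^*(T^-,\,T^+\oplus T^+\oplus FT^+)
\]
lies in degree $0$. Remark~\ref{rmk:tilt} gives an algebra with $6+6$ simple modules.

Now take $Z=T$, and put $Y_k=(S^{-k}T)[k]$. The summands of $Y_k$ have the same phases as those of $T$. By \eqref{eq:serre},
\begin{equation}\label{eq:Vk}
V_k=\Hom^*(i_0T,S^{-k}i_0T)\cong H_{2k}(Y_k)[-2k].
\end{equation}
For a sequence of edges $\gamma=(\gamma_1,\dots,\gamma_{2k})$, put
\[
W_\gamma=\Hom^*\bigl(T,\,M_1^{\gamma_1}M_2^{\gamma_2}\cdots M_{2k}^{\gamma_{2k}}Y_k\bigr).
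\]
Let $m(\gamma)\in[-k,k]$ be the number of odd $n$ with $\gamma_n=e_2$, minus the number of even such $n$. By Proposition~\ref{prop:rot}, the composite functor acts on phases by $f^{m(\gamma)}$. It follows that $W_\gamma\ne0$, since $T$ is a generator. By \eqref{eq:phase}, all degrees of $W_\gamma$ are $m(\gamma)\theta+O(1)$, with a constant independent of $\gamma$ and $k$.

By Theorem~\ref{thm:rec}, $H_{2k}(Y_k)$ is a quotient of $\bigoplus_\gamma W_\gamma$. Its degrees thus lie between $-k\theta-O(1)$ and $k\theta+O(1)$. The same theorem shows that $W_\gamma$ embeds in $H_{2k}(Y_k)$ whenever $\gamma_n\ne e_1$ for $n$ odd and $\gamma_n\ne e_0$ for $n$ even. This applies to
\[
\gamma=(e_2,e_1,e_2,e_1,\dots)\qquad\text{and}\qquad\gamma=(e_0,e_2,e_0,e_2,\dots),
\]
for which $m(\gamma)=k$ and $m(\gamma)=-k$. By \eqref{eq:Vk}, the largest and smallest degrees of $V_k$ are $(2\pm\theta)k+O(1)$. Lemmas~\ref{lem:gen} and~\ref{lem:V} complete the proof.
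\end{proof}

\begin{cor}\label{cor:dim}
If $c\notin\{0,\pm\frac12\}$, then both Serre dimensions in Theorem~\ref{thm:dim} are transcendental, and the points $(e^t,e^{h_t(S)})$ lie on no algebraic curve.
\end{cor}

\begin{proof}
The number $\zeta=e^{\sqrt{-1}\pi\theta}$ is algebraic. It is not a root of unity, because $\zeta+\zeta^{-1}=2c$ is rational but not an integer. So $\theta$ is irrational. By the Gelfond--Schneider theorem \cite[Ch.\,10]{Niven}, $(-1)^\theta$ is transcendental for every algebraic irrational $\theta$. Hence $\theta$ is transcendental.

Suppose that a non-trivial finite sum $\sum a_{pq}\,e^{pt+qh_t(S)}$, with $p,q\in\Zb$, vanished for all $t$. Since $h_t(S)/t\to2+\theta$, which is irrational, a single term would dominate the others as $t\to+\infty$. This is impossible.
\end{proof}

\subsection{Entropy}

\begin{thm}\label{thm:ent}
There is a finite-dimensional algebra of finite global dimension, with $17$ simple modules, whose Serre functor has $e^{h_0(S)}=1/z_0$, where $z_0$ is the solution in $(0,1)$ of
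\begin{equation}\label{eq:main}
\frac{8(1+z)}{(1-z)^3}+\frac{4}{1-z}\sum_{j\ge0}z^{2^j}=1+\frac1z.
\end{equation}
The number $e^{h_0(S)}$ is transcendental.
\end{thm}

\begin{proof}
Apply Proposition~\ref{prop:tower} with $N=2$ and affine coordinates $(y_1,y_2)$. Take $H$ to be the diagonal, and take
\[
x=(1,0),\qquad g_1(y_1,y_2)=(2y_1,y_2),\qquad g_2(y_1,y_2)=(y_1,y_2+1).
\]
The point $g^jx=(2^{j_1},j_2)$ lies on $H$ exactly when $j_2=2^{j_1}$. The computation in Appendix~\ref{app:ext} gives
\begin{equation}\label{eq:ckval}
c_k=8(k+1)^2+4\cdot\#\{j\ge0\mid 2^j\le k\}.
\end{equation}
So the left-hand side of \eqref{eq:main} is $\sum_kc_kz^k$, and \eqref{eq:main} is equation \eqref{eq:ck}.

If $z_0$ were algebraic, then \eqref{eq:main} would make $\sum_jz_0^{2^j}$ algebraic. But Mahler \cite{Mahler} proved that $\sum_jz^{2^j}$ is transcendental for every algebraic $z$ with $0<|z|<1$.
\end{proof}

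\begin{rmk}
Numerically $1/z_0\approx11.036$. In particular, $e^{h_0(S)}$ is not the spectral radius of the Coxeter matrix, nor of any other matrix with algebraic entries.
\end{rmk}

\begin{thm}\label{thm:undec}
There is no algorithm with the following behaviour. Its input is a pair of finite-dimensional $\Qb$-algebras of finite global dimension, given by structure constants. It decides whether the Serre functors of their complexifications have the same value of $h_0$.
\end{thm}

\begin{proof}
Let $P\in\Zb[y_1,\dots,y_{N-1}]$ with $N\ge2$. Let $H$ be the closure in $(\Pb^1)^N$ of the divisor $P^2+y_N^2=0$, and let $g_s$ add $1$ to the coordinate $y_s$. Put $x=(0,\dots,0)$ and $x'=(0,\dots,0,\frac12)$.

The algebras which Proposition~\ref{prop:tower} attaches to $(g,H,x)$ and $(g,H,x')$ are defined over $\Qb$. They are triangular matrix algebras built from $B_0$, the automorphisms $\varphi_s$, the cokernel of $H^0(T_0)\to H^0(T_0(H))$, and a fibre of $T_0$. So their structure constants can be computed from $P$.

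Let $c_k$ and $c_k'$ be the two sequences in \eqref{eq:ck}. The terms involving only $\Oc_H$, or only the point, are the same for both. The orbit of $x'$ misses $H$, since real points of $H$ in the affine chart have $y_N=0$. By \eqref{eq:pt} below,
\[
c_k-c_k'=4\cdot\#\{j\in[-k,k]^{N-1}\cap\Zb^{N-1}\mid P(j)=0\}.
\]
The solution $z_0$ of \eqref{eq:ck} decreases strictly when any coefficient is increased. So the two entropies agree if and only if $P$ has no integer zero. That property is undecidable \cite{Mat}.
\end{proof}

\subsection{Smooth projective varieties}

We use the following facts from \cite[Sec.\,2]{Add}, see also \cite{AL}. A functor $J$ with adjoints $L\dashv J\dashv R$ is \textsl{spherical} if its \textsl{cotwist} $Q=\cone(\id\to RJ)$ is an equivalence and $R\cong QL$.
\begin{itemize}
\item If $J$ is spherical, then its \textsl{twist} $\Psi=\cone(JR\to\id)$ is an autoequivalence, and $\Psi J\cong JQ[1]$.
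\item Pushforward along a smooth divisor $j:W\to Y$ is spherical, with cotwist $-\otimes\Oc_W(W)[-1]$.
\item If the cotwist of a spherical functor is a shift of the Serre functor, then its restriction to an admissible subcategory is spherical. The new cotwist is the same shift of the Serre functor of that subcategory.
\end{itemize}
The entropies of twist and cotwist are compared in general in \cite{Kim}. We give the short argument that we need.

\begin{thm}\label{thm:var}
There are a smooth projective variety $Y$ and an autoequivalence $\Psi$ of $D^b(Y)$ such that $e^{h_0(\Psi)}$ is the transcendental number of Theorem~\ref{thm:ent}.
\end{thm}

\begin{proof}
Let $\Dc$ be the category of Theorem~\ref{thm:ent}. It has a full exceptional collection, so by a theorem of Orlov \cite[Sec.\,5]{Orl16} it is an admissible subcategory of $D^b(W)$ for some smooth projective variety $W$. Let $Y$ be the projective completion of the total space of the canonical bundle $K_W$, and let $j:W\to Y$ be the zero section. Its normal bundle is $K_W$, so the cotwist of $j_*$ is a shift of the Serre functor of $W$.

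Hence $J=j_*|_{\Dc}$ is spherical, and its twist $\Psi$ satisfies $\Psi^mJ\cong JS^m$ up to shift. Here $S$ is the Serre functor of $\Dc$.

Let $G$ be the sum of $\dim Y+1$ consecutive powers of a very ample line bundle on $Y$. Then $G$ and $j^*G$ are generators \cite{Orl09}. The left adjoint $L$ of $J$ is $j^*$ followed by the projection onto $\Dc$, so $LG$ generates $\Dc$. Put
\[
s_m=\hom(LG,S^mLG),\qquad t_m=\hom(G,\Psi^mG).
\]
By adjunction and \eqref{eq:compare},
\[
s_m=\hom(G,\Psi^mJLG)\le\kappa\,t_m.
\]
Applying $\Psi^m$ to the triangle $JRG\to G\to\Psi G$ gives
\[
t_{m+1}\le t_m+\hom(LG,S^mRG)\le t_m+\kappa'\,s_m.
\]
Since $h_0(S)>0$, these two inequalities give $h_0(\Psi)=h_0(S)$.
\end{proof}

\begin{rmk}
The variety $Y$ has large dimension. We make no claim about algebraicity of entropy within special classes of varieties, such as K3 surfaces.
\end{rmk}

\appendix
\section{Computations}

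\subsection{The recursion on an annulus}\label{app:rec}

We treat the annulus with a leaf. The plain annulus is obtained by deleting every term which involves $u_m$.

The iterated left adjoints of $\Phi$ alternate between $\Phi$ and $\Phi^{-1}$. Put $G_m=S^{-m}G$. By Serre duality, the functors on the edge of the leaf are
\[
M_{2m+1}=\Hom^*(G_m,-),\qquad M_{2m+2}=-\otimes G_m.
\]
For $Y\in\Cc$, placed at the vertex $0$ or $1$ according to the parity of $n$, write $p_n(Y)=\dim H_n(Y)$. Also write $r_m(Y)=\hom(G_m,Y)$. The ring $\Zb[\Phi^{\pm1}]$ acts on the right of such functions by $(p\,\Phi)(Y)=p(\Phi Y)$. Theorem~\ref{thm:rec} at the three vertices says that $p_{-1}=0$ and, for $m\ge0$,
\begin{align}
p_{2m+1}&=p_{2m}(1+\Phi)-p_{2m-1}+u_mr_m,\label{eq:odd}\\
p_{2m+2}&=p_{2m+1}(1+\Phi^{-1})-p_{2m},\label{eq:even}\\
u_{m+1}&=p_{2m+1}(G_m)-u_m.\label{eq:u}
\end{align}

Write $\langle s,t\rangle=\sum_{j=s}^t\Phi^j$, which is zero for $t=s-1$. For $s\le t$ we have
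\begin{align*}
\langle s,t\rangle(1+\Phi)-\langle s+1,t\rangle&=\langle s,t+1\rangle,\\
\langle s,t\rangle(1+\Phi^{-1})-\langle s,t-1\rangle&=\langle s-1,t\rangle.
\end{align*}
By induction, the solution of \eqref{eq:odd} and \eqref{eq:even} is therefore
\begin{align}
p_{2m}&=p_0\langle-m,m\rangle+\sum_{l<m}u_l\,r_l\,\langle l-m,\,m-l-1\rangle,\label{eq:s1}\\
p_{2m+1}&=p_0\langle-m,m+1\rangle+\sum_{l\le m}u_l\,r_l\,\langle l-m,\,m-l\rangle.\label{eq:s2}
\end{align}

\begin{proof}[Proof of Proposition~\ref{prop:ann}]
Take $Z=X$, so that $p_0=\hom(X,-)$. By \eqref{eq:serre}, the number to be computed is $p_{2k}(S^{-k}Y)$. It is given by the first term of \eqref{eq:s1}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:renew} and \eqref{eq:bound}]
Here $p_0=\hom(T,-)$ and $u_0=1$. We have $r_l(\Phi^jG_m)=\hom(G,\Phi^jS^{-(m-l)}G)$. Inserting \eqref{eq:s2} into \eqref{eq:u} gives \eqref{eq:renew}, with
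\[
b_m=\sum_{j=-m}^{m+1}\hom(T,\Phi^jS^{-m}G).
\]
This is polynomially bounded because $(\Cc,\Phi)$ is slow. By \eqref{eq:serre},
\[
\hom(i_0Z,S^{-m}i_0Z)=u_m+p_{2m}(S^{-m}T).
\]
Evaluate \eqref{eq:s1} at $S^{-m}T$. The first term and the coefficient of each $u_l$ are bounded by one polynomial in $m$, again because the pair is slow. This gives \eqref{eq:bound}.
\end{proof}

\subsection{Extension groups}\label{app:ext}

Let $H$ be an effective divisor on a smooth projective variety, let $y$ be a point, and let $L$ be a line bundle. The resolution $\Oc(-H)\to\Oc$ of $\Oc_H$ and Serre duality give
\begin{equation}\label{eq:pt}
\hom(\Oc_H\otimes L,\Oc_y)=\hom(\Oc_y,\Oc_H\otimes L)=
\begin{cases}2&y\in H,\\0&y\notin H.\end{cases}
\end{equation}

\begin{proof}[Proof of \eqref{eq:ckval}]
Shifts do not affect $\hom$, so the sum in \eqref{eq:ck} has four parts. Put $\nu_k=\#\{j\ge0\mid2^j\le k\}$.
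\begin{itemize}
\item \textsl{From the point to the point.} We have $g^jx=x$ only for $j=0$. The contribution is $\hom(\Oc_x,\Oc_x)=4$.

\item \textsl{From $H$ to $H$.} For $j\ne0$, the curves $H$ and $g^jH$ are distinct and irreducible of bidegree $(1,1)$. They meet in a scheme of length $2$. The only non-zero local Ext sheaf is a sheaf of length $2$ on that scheme, so each such $j$ contributes $2$.

For $j=0$ we have $K^{-1}|_H\cong\Oc(4)$ and $\Oc_H(H)\cong\Oc(2)$. The contribution is
\[
h^0(\Oc(4k))+h^0(\Oc(4k+2))=8k+4.
\]
The total for this part is $2\bigl((2k+1)^2-1\bigr)+8k+4$.

\item \textsl{From $H$ to the point.} We have $g^jx\in H$ if and only if $j_2=2^{j_1}$. There are $\nu_k$ such $j$ in $[-k,k]^2$. By \eqref{eq:pt} the contribution is $2\nu_k$.

\item \textsl{From the point to $H$.} We have $x\in g^jH$ if and only if $g^{-j}x\in H$. The contribution is again $2\nu_k$.
\end{itemize}
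The sum is $8k^2+16k+8+4\nu_k=8(k+1)^2+4\nu_k$.
\end{proof}

\end{document}
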